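\documentclass{amsart}

\usepackage{amssymb,amsmath}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\modcat}{mod}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rad}{rad}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\Ob}{\mathcal O}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}

\title{Exceptional collections on del Pezzo surfaces over non-closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that any two maximal exceptional collections on a del Pezzo surface over a field of characteristic zero are related by mutations and rotations. Their endomorphism algebras and their residual category therefore depend only on the surface. We also prove that a geometrically rational surface over a perfect field is rational precisely when it has a full exceptional collection whose endomorphism algebras are fields.
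\end{abstract}

\maketitle

Let $X$ be a smooth projective geometrically integral surface over a perfect field $k$, with canonical bundle $\omega$, and let $\D(X)$ be its bounded derived category of coherent sheaves. An object $E$ is exceptional if $\End(E)$ is a division algebra and $\Hom(E,E[i])=0$ for $i\neq0$. An exceptional collection is a sequence $\E=(E_1,\ldots,E_m)$ of exceptional objects with $\Hom^\bullet(E_j,E_i)=0$ for $i<j$. Its residual category $\E^\perp$ consists of those $M$ with $\Hom^\bullet(E_i,M)=0$ for all $i$. We call $\E$ full if $\E^\perp=0$, and maximal if $\E^\perp$ contains no exceptional object.

One obtains new collections by mutating two adjacent members, and by the rotation
\[ (E_1,\ldots,E_m)\mapsto(E_2,\ldots,E_m,E_1\otimes\omega^{-1}). \]
Two collections are equivalent if they are linked by a sequence of these operations and their inverses. For full collections, rotation is itself a product of mutations.

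If $k=\mathbb C$ and $X$ is a del Pezzo surface, then a theorem of Kuleshov and Orlov \cite{KO} says that every maximal collection is full and that all full collections are equivalent. This is one of the few known cases of the transitivity conjecture of Bondal and Polishchuk \cite{BP}. The recent refinements in \cite{Bousseau,NVdB} also concern algebraically closed fields. The theorem does not extend to all rational surfaces, by Krah's example \cite{Krah}.

Over a non-closed field there may be no full collection, and this failure is expected to reflect the irrationality of $X$. Following Kuznetsov \cite{Kuznetsov}, Auel and Bernardara \cite{AB1,AB2} proposed to study what remains of $\D(X)$ after removing the derived categories of fields. This raises two problems. The first is whether what remains depends on the choices made. The second is whether a geometrically rational surface is rational exactly when nothing need remain, that is, when it has a full exceptional collection whose endomorphism algebras are fields. The latter is the arithmetic form of a conjecture attributed to Orlov.

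Auel and Bernardara established the rationality criterion for del Pezzo surfaces of degree at least five and for those of Picard rank one \cite{AB1}. Vial proved rationality when all the endomorphism algebras equal $k$ \cite{Vial}, in which case the Galois action on the Picard group is trivial. The criterion fails for threefolds \cite{BDLM}. In \cite{AB1,BD}, and most completely in the work of Elagin, Schneider and Shinder \cite{ESS}, one attaches particular decompositions to a surface using the minimal model program and compares them along Sarkisov links. This gives birational invariants, and a rationality criterion in terms of those decompositions. It does not say how an arbitrary exceptional collection is related to them.

We show in Theorem \ref{main} that, on a del Pezzo surface over any field of characteristic zero, all maximal exceptional collections are equivalent. Hence the residual category and the list of division algebras are invariants of the surface, and if one full collection exists, then every collection extends to a full one and the braid group acts transitively. This answers the first problem for exceptional collections on del Pezzo surfaces. We make no claim about decompositions having several non-exceptional components. In Theorem \ref{rational} we solve the second problem for all geometrically rational surfaces over perfect fields, minimal or not.

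The plan for Theorem \ref{main} comes from Hubery's proof that the cluster complex of an hereditary artin algebra is connected \cite{Hubery}, which also had to pass from algebraically closed fields to division algebras. There, one inducts through perpendicular categories and makes each step of a descent inside an hereditary category of rank two. The size of an exceptional module is measured by its length divided by the square root of the length of its endomorphism ring. Here the perpendicular category of a contractible curve is the derived category of a simpler surface, each exceptional pair generates an hereditary category of rank two, and the measure becomes
\[ \mu(E):=\rk E\big/\sqrt{\dim_k\End(E)}. \]

The square root is needed. For example, on a quintic del Pezzo surface of Picard rank one there are exceptional bundles with the following invariants.
\[ \begin{array}{l|cccc}
\text{slope}&0&5/3&2&5/2\\\hline
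\text{rank}&1&3&5&2\\
\text{rank of a summand over }\bar k&1&3&1&2\\
\mu^2&1&9&5&4
\end{array} \]
The third bundle is produced by mutation between the first and the fourth, and the second between the first and the third. Only in the last row is each new bundle larger than both of its parents. In Proposition \ref{measure} we see that $\mu$ is exactly the quantity occurring in the Riemann--Roch formula.

The first two sections collect what we need about base change and about del Pezzo surfaces over algebraically closed fields. Theorem \ref{KO} is quoted, and is our only reason for assuming characteristic zero. Proposition \ref{descent} and Theorem \ref{contraction} adapt the argument of \cite{KO}, where a single $(-1)$-curve is contracted. We have to contract a whole Galois orbit at once, and to keep the collection defined over $k$ at every step.

Most of the minimal surfaces which end the induction have no counterpart over $\mathbb C$. We treat them using $\mu$, by an argument going back to Drezet and Le Potier \cite{DLP} for the plane. In Picard rank one the values of $\mu$ are, up to constants, the variables in the Markov-type equations of Karpov and Nogin \cite{KN}. Corollary \ref{invariants} is the analogue of the final result of \cite{Hubery} on endomorphism rings. The proof of Theorem \ref{rational} is independent of the descent. It rests on Proposition \ref{type-A}, an elementary statement about root lattices which we have not seen elsewhere.

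\section{Base Change and Mutations}

We write $G$ for the Galois group of an algebraic closure $\bar k/k$, and a bar for base change to $\bar k$. The canonical class is $K$ and the Picard rank of $X$ is $\rho$. An exceptional object is identified with its shifts. Two objects are orthogonal if $\Hom^\bullet$ vanishes between them in both directions, and a sheaf $F$ is rigid if $\Ext^1(F,F)=0$.

\begin{Lem}\label{constituents}
\begin{enumerate}
\item If $E$ is exceptional, then $\bar E\cong\bigoplus_{j=1}^pP_j^e$, where the $P_j$ are pairwise orthogonal exceptional objects forming one $G$-orbit. We have $\dim_k\End(E)=pe^2$, and $\End(E)$ is a field if and only if $e=1$.
\item Each $G$-orbit of pairwise orthogonal exceptional sheaves on $\bar X$ arises in this way from a unique exceptional sheaf on $X$.
\end{enumerate}
\end{Lem}

We call the $P_j$ the constituents of $E$.

\begin{proof}
Since $k$ is perfect, $\End(\bar E)=\End(E)\otimes\bar k$ is a product of matrix algebras which $G$ permutes transitively. This gives (1).

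For (2), define one member of the orbit over a finite Galois extension and push it forward to $X$. The resulting sheaf becomes a sum of members of the orbit over $\bar k$. So it has a semisimple endomorphism algebra and no higher self-extensions, and any indecomposable summand will do. If $E$ and $E'$ have the same constituents, then $\End(E\oplus E')$ is semisimple and $\Hom(E,E')\neq0$, whence $E\cong E'$.
\end{proof}

An exceptional object generates an admissible subcategory, so the formalism of \cite{Bondal,BK} applies. The mutations of an exceptional pair $(A,B)$ are $(L_AB,A)$ and $(B,R_BA)$, where $L_AB$ is the component of $B$ in $A^\perp$ and $R_BA$ is the component of $A$ in ${}^\perp B$. Mutation commutes with base change, preserves endomorphism algebras, and transposes an orthogonal pair.

\begin{Lem}\label{formal}
\begin{enumerate}
\item Equivalent collections have equivalent residual categories and, up to order, isomorphic endomorphism algebras. In particular, equivalence preserves maximality.
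\item Equivalent full collections are related by mutations alone.
\item If $\E$ is maximal and all its members occur in a collection $\E'$, then $\E$ and $\E'$ are related by mutations.
\end{enumerate}
\end{Lem}

\begin{proof}
Mutations do not change $\E^\perp$. By Serre duality we have a semiorthogonal decomposition
\[ \D(X)=\langle E_m\otimes\omega,\E^\perp,E_1,\ldots,E_{m-1}\rangle. \]
Left mutation through $E_m\otimes\omega$ is therefore an equivalence from $\E^\perp$ to the residual category of the rotated collection. If $\E^\perp=0$, then $E_m\otimes\omega$ is the left mutation of $E_m$ through all the other members. This proves (1) and (2).

In (3), any additional member of $\E'$ could be mutated to the front, giving an exceptional object of $\E^\perp$. So the two collections have the same members, and they differ by transpositions of adjacent orthogonal pairs.
\end{proof}

\section{Del Pezzo Surfaces}

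From here until Section \ref{sec-rational}, $k$ has characteristic zero and $X$ is a del Pezzo surface of degree $d=K^2$. The slope of a sheaf $E$ of positive rank is $s(E):=-K\cdot c_1(E)/\rk E$, and we put $s(E):=\infty$ if $E$ is supported on a curve.

The following results are proved over $\mathbb C$ in \cite{Gorodentsev,KO}. They carry over to $\bar k$ by the Lefschetz principle.

\begin{Thm}[Gorodentsev, Kuleshov-Orlov]\label{KO}
The following hold on $\bar X$.
\begin{enumerate}
\item Up to shift, an exceptional object is either a vector bundle or a line bundle on a $(-1)$-curve.
\item Exceptional bundles are stable with respect to $s$.
\item If $(P,Q)$ is an exceptional pair of sheaves, then $\Ext^2(P,Q)=0$, and at most one of $\Hom(P,Q)$ and $\Ext^1(P,Q)$ is non-zero.
\item A rigid vector bundle is a direct sum of exceptional bundles.
\item Every exceptional collection is part of a full one, and any two full collections are related by mutations.
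\end{enumerate}
\end{Thm}

We may thus regard each exceptional object on $X$ as a vector bundle or a torsion sheaf. It has the same slope as its constituents. Note that $\chi(P,Q)=-C\cdot C'$ when $P$ and $Q$ are line bundles on $(-1)$-curves $C$ and $C'$. Hence the torsion constituents of an exceptional collection lie on pairwise disjoint curves.

\begin{Lem}\label{pairs}
\begin{enumerate}
\item Let $(E,F)$ be an exceptional pair of sheaves on $X$. Then $\Ext^2(E,F)=0$. Moreover, $\Hom(E,F)\neq0$ if and only if $s(E)<s(F)$, and $\Ext^1(E,F)\neq0$ if and only if $s(E)>s(F)$.
\item If $E\not\cong F$ are exceptional bundles with $s(E)\leq s(F)$, then $\Hom(F,E)=0$.
\item Let $F$ be a vector bundle on $X$ with $\Ext^i(F,F)=0$ for $i>0$. Then its distinct indecomposable summands, in order of increasing slope, form an exceptional collection.
\end{enumerate}
\end{Lem}

\begin{proof}
For constituents $P$ of $E$ and $Q$ of $F$, Riemann--Roch gives
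\[ \chi(P,Q)=\chi(P,Q)-\chi(Q,P)=\rk Q\,(K\cdot c_1(P))-\rk P\,(K\cdot c_1(Q)). \]
So (1) follows from Theorem \ref{KO}(3). A non-zero map between stable bundles which does not increase the slope is an isomorphism, so (2) follows from Lemma \ref{constituents}(2).

For (3), let $A$ be an indecomposable summand of $F$. Then $\End(A)/\rad\End(A)$ is a division algebra, so the indecomposable summands of $\bar A$ form one $G$-orbit. They are exceptional by Theorem \ref{KO}(4), and stable of the same slope. Thus $\End(A)$ is semisimple and $A$ is exceptional. Now apply (2).
\end{proof}

For an exceptional bundle $E$ on $X$ we set
\[ \nu(E):=\frac{c_1(E)}{\rk E}\in\Pic(\bar X)^G\otimes\mathbb Q \quad\textrm{and}\quad \mu(E):=\frac{\rk E}{\sqrt{\dim_k\End(E)}}. \]
If $E$ has $p$ constituents, each of rank $r$, then $\mu(E)^2=pr^2$ is a positive integer.

\begin{Prop}\label{measure}
Let $E$ and $F$ be exceptional bundles, and write $\nu(F)-\nu(E)=-aK+w$ with $w\cdot K=0$.
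\begin{enumerate}
\item If $(E,F)$ is an exceptional pair, then $\mu(E)^{-2}+\mu(F)^{-2}=da(1-a)-w^2$.
\item If $E\not\cong F$ and $|a|<1$, then $\mu(E)^{-2}+\mu(F)^{-2}\leq d|a|(1-|a|)-w^2$.
\end{enumerate}
In particular, $E$ is determined by $\nu(E)$.
\end{Prop}

\begin{proof}
Put $\xi:=\nu(F)-\nu(E)$ and $\Delta(E):=\frac12\nu(E)^2-\mathrm{ch}_2(E)/\rk E$. Riemann--Roch reads
\[ \chi(F,E)=\rk E\,\rk F\,\big(1+\tfrac12\xi\cdot(\xi+K)-\Delta(E)-\Delta(F)\big). \]
Taking $F=E$ shows that $1-2\Delta(E)=\mu(E)^{-2}$. Therefore
\[ \chi(F,E)=\tfrac12\rk E\,\rk F\,\big(\mu(E)^{-2}+\mu(F)^{-2}-da(1-a)+w^2\big), \]
which gives (1). In (2) we may assume that $a\geq0$, so that $0\leq s(F)-s(E)<d$. Then $\Hom(F,E)$ and $\Ext^2(F,E)\cong\Hom(E,F\otimes\omega)^\ast$ both vanish by Lemma \ref{pairs}(2), so $\chi(F,E)\leq0$.
\end{proof}

\section{Reduction to Rank Two}

We use two facts about an hereditary artin algebra $\Lambda$ with two simple modules. First, every exceptional sequence of modules is part of an exceptional pair, and any two exceptional pairs are related by mutations \cite{Ringel}. Second, every rigid module is a direct sum of copies of the two members of an exceptional pair, namely the summands of a tilting module which completes it; see \cite{Hubery}.

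\begin{Lem}\label{rank-two}
Let $(A,B)$ be an exceptional pair of sheaves on $X$.
\begin{enumerate}
\item Every exceptional collection in $\langle A,B\rangle$ is part of a pair obtained from $(A,B)$ by mutations.
\item Suppose that $s(A)>s(B)$, and let $0\to B^y\to H\to A^x\to0$ be exact, with $H$ rigid and $x,y>0$. Then mutations take $(A,B)$ to a pair of sheaves $(A',B')$ such that $H\cong(A')^u\oplus(B')^v$, where $u,v\geq0$ and $u+v<x+y$.
\end{enumerate}
\end{Lem}

\begin{proof}
If $s(A)\leq s(B)$, then $A\oplus B$ is a tilting object in $\langle A,B\rangle$ by Lemma \ref{pairs}(1). Otherwise $U:=R_BA$ is the universal extension
\begin{equation}\label{universal}
0\to B^c\to U\to A\to0,\quad c>0,
\end{equation}
we have $s(B)<s(U)<s(A)$, and $B\oplus U$ is a tilting object. In either case the endomorphism algebra $\Lambda$ is a triangular matrix algebra with two division algebras on the diagonal. So $\Lambda$ is hereditary and $\langle A,B\rangle\simeq\D^b(\modcat\Lambda)$. This proves (1).

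In the second case $A$ and $B$ correspond to the two simple modules. Hence every module corresponds to a sheaf, and $H$ to a rigid module of length $x+y$. This gives the pair $(A',B')$. Since $\Ext^1(A,B)\neq0$, the module $H$ is not semisimple, so it has fewer than $x+y$ indecomposable summands.
\end{proof}

\begin{Prop}\label{descent}
Let $(A_1,\ldots,A_l)$ be an exceptional collection of sheaves. Let $F$ be a rigid sheaf having a filtration
\[ F=F_1\supset\cdots\supset F_{l+1}=0,\quad F_i/F_{i+1}\cong A_i^{x_i},\quad x_i\geq0. \]
Then mutations take $(A_1,\ldots,A_l)$ to a collection containing every indecomposable summand of $F$.
\end{Prop}

\begin{proof}
We use induction on $\sum x_i$. A member with $x_i=0$ can be mutated to the front without changing the others, and then ignored. So assume that all $x_i>0$. If the slopes $s(A_i)$ are non-decreasing, then $\Ext^1(A_i,A_j)=0$ for all $i,j$ by Lemma \ref{pairs}(1), and $F\cong\bigoplus A_i^{x_i}$.

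Otherwise $s(A_i)>s(A_{i+1})$ for some $i$. We claim that $H:=F_i/F_{i+2}$ is rigid. By Lemma \ref{pairs}(1), $\Ext^2$ vanishes between any two sheaves filtered by the $A_j$. Consider an exact sequence $0\to M'\to M\to M''\to0$ of such sheaves, with $M$ rigid and $\Hom^\bullet(M',M'')=0$. Then
\[ \Ext^1(M',M')\cong\Ext^1(M',M) \quad\textrm{and}\quad \Ext^1(M'',M'')\cong\Ext^1(M,M'') \]
are both quotients of $\Ext^1(M,M)=0$. Applying this to $F_i\subset F$, and then to $F_{i+2}\subset F_i$, proves the claim.

Now replace $(A_i,A_{i+1})$ by the pair given by Lemma \ref{rank-two}(2), and $F_{i+1}$ by the preimage of $(B')^v$ in $F_i$. This lowers $\sum x_i$.
\end{proof}

\section{Contractions}

We first bring a maximal collection into a convenient position.

\begin{Lem}\label{sorting}
Every maximal collection is equivalent to a collection of vector bundles such that
\[ s(E_1)\leq\cdots\leq s(E_m)<s(E_1)+d. \]
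\end{Lem}

\begin{proof}
Suppose that all members of $\E$ are torsion, with constituents $\Ob_C(n_C)$ on disjoint curves $C$. The divisor $\gamma:=-\sum(n_C+1)C$ is defined over $k$, and $\Hom^\bullet(\Ob(\gamma),\Ob_C(n_C))=0$. So $\Ob(\gamma)$ can be appended to $\E$, contrary to Lemma \ref{formal}(3). Thus some member is a bundle. If a bundle and a torsion sheaf are adjacent, then they are not orthogonal, and mutating the torsion sheaf gives an object of non-zero rank. We may therefore assume that all members are bundles.

Suppose that all members but the first are in order of slope. Move the first to the right, using (\ref{universal}), for as long as its slope exceeds that of its right neighbour. The result is in order, and the other members are unchanged. The slope of the moving member has not increased, and the least slope in the collection has not decreased. By induction on $m$ we can therefore put any collection of bundles in order.

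If now $s(E_m)\geq s(E_1)+d$, then we rotate $E_m\otimes\omega$ to the front and insert it as above. The least slope does not decrease, and the sum of the slopes falls by at least $d$. This can happen only finitely many times.
\end{proof}

For the rest of this section, $\pi\colon X\to X'$ is the blow-up of a closed point. Then $X'$ is a del Pezzo surface of Picard rank $\rho-1$, and the exceptional divisor $Z$ is a projective line over the residue field. The sheaf $S:=\Ob_Z(Z)=\Ob_Z(-1)$ is exceptional, and $\D(X)=\langle S,\pi^\ast\D(X')\rangle$ by \cite{Orlov}.

\begin{Lem}\label{restriction}
Every maximal collection is equivalent to a collection of bundles whose direct sum $F$ satisfies
\[ \Ext^i(F,F)=0\ \textrm{ for }i>0 \quad\textrm{and}\quad F|_Z\cong\Ob_Z(-1)^u\oplus\Ob_Z^v. \]
\end{Lem}

\begin{proof}
Start from Lemma \ref{sorting}. Members of equal slope are orthogonal, so we may arrange them so that $\nu(E_i)\cdot\bar Z$ is non-decreasing. Define $E_i$ for all $i\in\ZZ$ by $E_{i+m}=E_i\otimes\omega^{-1}$. The slopes are non-decreasing, and $s(E_m)<s(E_{m+1})$. Any $m$ consecutive terms form a collection equivalent to the given one, and their sum has no higher self-extensions by Lemma \ref{pairs}(1).

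Let $\alpha_i$ and $\beta_i$ be the least and greatest degrees in the splitting of $E_i|_Z$, so that $\alpha_{i+m}=\alpha_i+1$. We claim that
\begin{equation}\label{spread}
\beta_i\leq\alpha_j+1\quad\textrm{for }i\leq j<i+m.
\end{equation}
Fix a component $C$ of $\bar Z$, and let $P$ and $Q$ be constituents of $E_i$ and $E_j$. It is enough to show that the middle term of the exact sequence
\[ 0=\Ext^1(P,Q)\to H^1(C,P^\ast\otimes Q|_C)\to\Ext^2(P,Q(-C)) \]
is zero. The last term is dual to $\Hom(Q,P(K+C))$, and
\[ s(P(K+C))=s(P)-d+1\leq s(P)\leq s(Q). \]
If this term is non-zero, then stability forces $s(P)=s(Q)$ and $Q\cong P(K+C)$. As $\bar Z$ is $G$-invariant, we get
\[ \nu(E_j)\cdot\bar Z-\nu(E_i)\cdot\bar Z=(K+C)\cdot\bar Z<0. \]
This is absurd if $i=j$, and contradicts our ordering if $i<j$. So (\ref{spread}) holds.

Let $t$ be the greatest index with $\alpha_t\leq-2$. For $t<i\leq t+m$ we have $\alpha_i\geq-1$ and $\beta_i\leq\alpha_{t+m}+1\leq0$. Thus $(E_{t+1},\ldots,E_{t+m})$ is as required.
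\end{proof}

\begin{Thm}\label{contraction}
Every maximal collection on $X$ is equivalent to $(S,\pi^\ast\A)$ for some maximal collection $\A$ on $X'$. Equivalent collections on $X'$ give equivalent collections on $X$.
\end{Thm}

\begin{proof}
Take the collection $\E$ and the bundle $F$ of Lemma \ref{restriction}, and form the elementary modification
\[ 0\to F'\to F\to S^u\to0. \]
Then $F'$ is a bundle, and $F'|_Z$ is an extension of $\Ob_Z^v$ by $S^u(-Z)\cong\Ob_Z^u$, so is trivial. Hence $\Hom^\bullet(F',S)=0$, and $F'\cong\pi^\ast F''$ for a bundle $F''$ on $X'$.

We have $\Ext^i(F'',F'')\cong\Ext^i(F',F')\cong\Ext^i(F',F)$, and for $i>0$ this embeds in $\Ext^{i+1}(S^u,F)$. Moreover, $\Ext^2(S,F)$ is dual to $\Hom(F|_Z,\Ob_Z(-2))=0$. Thus $F''$ has no higher self-extensions, and its summands form an exceptional collection $\A$ on $X'$ by Lemma \ref{pairs}(3).

The sheaf $F$ now has a filtration as in Proposition \ref{descent} with respect to $(S,\pi^\ast\A)$. So this collection mutates to one containing all the members of $\E$, and is equivalent to $\E$ by Lemma \ref{formal}(3). The residual category of $(S,\pi^\ast\A)$ is the left mutation of $\pi^\ast\A^\perp$ through $S$, so $\A$ is maximal.

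Mutations of $\A$ lift to $X$, since $\pi^\ast$ is fully faithful. For rotations, let $A$ be the last member of $\A$. Rotate $\pi^\ast A\otimes\omega$ to the front, and mutate it to the right through $S$. Since $\omega=\pi^\ast\omega_{X'}(Z)$, there is a triangle
\[ \pi^\ast(A\otimes\omega_{X'})\to\pi^\ast A\otimes\omega\to\pi^\ast(A\otimes\omega_{X'})\otimes S\to \]
whose third term lies in $\langle S\rangle$. The result of the mutation is therefore $\pi^\ast(A\otimes\omega_{X'})$.
\end{proof}

\section{Minimal Surfaces}

In this section $X$ is minimal, meaning that $\bar X$ has no $G$-orbit of disjoint $(-1)$-curves. All exceptional sheaves on $X$ are then bundles.

By \cite{Iskovskikh1}, either $\rho=1$, or else $\rho=2$ and both extremal contractions are conic bundles. In the first case $d\neq7$, and $\bar X\cong\PP^1\times\PP^1$ if $d=8$. In the second case let $f_1$ and $f_2$ be the classes of the geometric fibres. From $f_i^2=0$ and $K\cdot f_i=-2$ we obtain
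\[ f_1+f_2=-\tfrac4dK \quad\textrm{and}\quad f_1\cdot f_2=\tfrac8d, \]
so $d\in\{1,2,4,8\}$.

\begin{Prop}\label{rho1-small}
If $\rho=1$ and $d\leq4$, then every maximal collection is equivalent to $(\Ob)$.
\end{Prop}

\begin{proof}
Here $w=0$ in Proposition \ref{measure}. Suppose that an exceptional bundle $E$ is not a power of $\omega$. Comparing it with the nearest such power gives $1+\mu(E)^{-2}\leq d/4\leq1$, a contradiction. Two powers of $\omega$ never form an exceptional pair, since $2=da(1-a)$ has no integer solution. Finally, all powers of $\omega$ are related by rotation.
\end{proof}

\begin{Prop}\label{large}
If $d\geq5$, then all maximal collections are full and equivalent.
\end{Prop}

\begin{proof}
If $\rho=2$, then $d=8$ and $G$ acts trivially on $\Pic(\bar X)$. Each exceptional bundle on $\bar X$ is determined by $\nu$, so is $G$-invariant. By Lemma \ref{constituents}, collections on $X$ correspond bijectively to collections on $\bar X$, and Theorem \ref{KO}(5) applies.

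Now let $\rho=1$. We recall from \cite{KN,AB1} a full collection on $\bar X$ consisting of three blocks of pairwise orthogonal bundles. For $d=9$ it is $(\Ob,\Ob(1),\Ob(2))$. For $d=8,6,5$ the first block is $\Ob$, and the second consists of the line bundles $\Ob(f)$, where $f$ runs through the fibre classes of the conic bundle structures on $\bar X$. The third consists respectively of $\Ob(1,1)$, of the two pull-backs of $\Ob_{\PP^2}(1)$, and of the exceptional bundle of rank two with $c_1=-K$. Each block is $G$-invariant, and is a single orbit because $K_0(\bar X)^G$ has rank three. We thus obtain a full collection of length three on $X$. Call a collection standard if it is equivalent to this one.

Write $\nu(E)=-x(E)K$. The values of $x$ on our collection are $0,\frac13,\frac23$ if $d=9$, and $0,\frac2d,\frac12$ otherwise. So, given an exceptional bundle $E$, some rotation $(A,B,C)$ of it satisfies
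\begin{equation}\label{bracket}
x(A)\leq x(E)\leq x(B)\leq x(A)+\tfrac12.
\end{equation}
We show that $E$ belongs to a standard collection.

Let $(A,B,C)$ be any standard collection satisfying (\ref{bracket}), and let $M$ be any exceptional bundle with $x(A)<x(M)<x(B)$. The function $a(1-a)$ is strictly increasing on $[0,\frac12]$, so Proposition \ref{measure} gives
\[ \mu(A)^{-2}+\mu(M)^{-2}<\mu(A)^{-2}+\mu(B)^{-2}. \]
Hence $\mu(M)>\mu(B)$, and in the same way $\mu(M)>\mu(A)$.

Mutate to $(A,C',B)$. By Proposition \ref{measure}(1) we have $x(A)<x(C')<x(B)$, so $\mu(C')$ exceeds both $\mu(A)$ and $\mu(B)$. One of the pairs $(A,C')$ and $(C',B)$ again satisfies (\ref{bracket}), and it begins a standard collection. This step increases the integer $\mu(A)^2+\mu(B)^2$, which is less than $2\mu(E)^2$ whenever $x(A)<x(E)<x(B)$. So eventually $x(E)$ equals $x(A)$ or $x(B)$, and then $E$ is $A$ or $B$.

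Finally, let $(E_1,\ldots,E_m)$ be maximal, and choose a standard collection $(A,B,E_m)$. Then $E_1,\ldots,E_{m-1}$ lie in $E_m^\perp=\langle A,B\rangle$, and we conclude by Lemmas \ref{rank-two}(1) and \ref{formal}(3).
\end{proof}

\begin{Prop}\label{rho2-small}
If $\rho=2$ and $d\leq4$, then all maximal collections have length two and are equivalent.
\end{Prop}

\begin{proof}
Put $N:=\Pic(\bar X)^G$. Each conic bundle on $\bar X$ has a section and a reducible fibre. Intersecting with the section and with a component of the fibre shows that $N=\ZZ K+\ZZ f_i$ for $i=1,2$. For $\gamma\in N$, let $L_\gamma$ be the exceptional bundle with constituent $\Ob(\gamma)$. It has $\nu=\gamma$ and $\mu=1$.

We write $(a,b)$ for the class $-aK+\frac b2(f_1-f_2)$. Thus $f_1=(\frac2d,1)$ and $f_2=(\frac2d,-1)$, and in Proposition \ref{measure} we have $-w^2=4b^2/d$.

We first find the exceptional pairs $(L_\gamma,L_{\gamma+\xi})$. Write $\xi=-xK+yf_1$ and $t=2x-1$. The condition $\xi\cdot(\xi+K)=-2$ becomes $t(dt+8y)=d-8$ with $t$ odd. Its solutions are $(t,y)=\pm(1,-1)$ and $\pm(\frac8d-1,-1)$, that is,
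\begin{equation}\label{xi}
\xi\in\{f_1,\ f_2,\ -K-f_1,\ -K-f_2\}.
\end{equation}
Conversely, $(L_\gamma,L_{\gamma+f_i})$ is exceptional because $H^\bullet(\Ob(-f_i))=0$, and the other two values arise by rotation. Since $y$ is always odd, no three of the $L_\gamma$ form an exceptional collection.

When $d=1$ we have $N=\ZZ^2$, and there are further bundles. For $\xi=(-1,\pm1)$ the space $\Ext^1(\Ob(\gamma),\Ob(\gamma+\xi))$ is one-dimensional, so the pair $(L_\gamma,L_{\gamma+\xi})$ mutates to
\begin{equation}\label{A2}
(L_{\gamma+\xi},V)\quad\textrm{and}\quad(V,L_\gamma),\quad\textrm{where }\nu(V)=\gamma+\tfrac12\xi\textrm{ and }\mu(V)=2.
\end{equation}
This gives one bundle $V$ for each point of $(\frac12+\ZZ)^2$.

We claim that there are no other exceptional bundles. Suppose that $E$ is one, and write $\nu(E)-\gamma=(a,b)$ with $\gamma\in N$ and $|a|<1$. By Proposition \ref{measure}(2),
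\begin{equation}\label{far}
1<d|a|(1-|a|)+4b^2/d.
\end{equation}
If $d=4$, then $N=\ZZ f_1+\ZZ f_2$ and we can choose $\gamma$ so that $2|a|+|b|\leq1$. If $d=2$, then $N=\ZZ^2$ and we can arrange that $|a|,|b|\leq\frac12$. Both contradict (\ref{far}). If $d=1$, we again take $|a|,|b|\leq\frac12$. Comparing $E$ with the nearest $V$ gives
\[ \tfrac14<(\tfrac12-|a|)(\tfrac12+|a|)+(1-2|b|)^2, \]
whence $2|b|<1-|a|$. The right hand side of (\ref{far}) is then less than $1-|a|$, a contradiction.

Still with $d=1$, Proposition \ref{measure}(1) shows that two bundles of type $V$ never form a pair. For a mixed pair it gives $(2b)^2-(a-\frac12)^2=1$ with $a,b\in\frac12+\ZZ$, so $(a,b)=(\frac12,\pm\frac12)$. Hence all mixed pairs occur in (\ref{A2}). It follows, for each $d$, that a collection of length at least two can be mutated until it consists of bundles $L_\gamma$. Since each exceptional bundle belongs to a pair, the maximal collections are precisely the pairs.

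The pair $(L_\gamma,L_{\gamma+f_i})$ mutates to $(L_{\gamma+f_i},L_{\gamma+2f_i})$, by the Euler sequence on $\PP^1$, and rotating twice replaces $\gamma$ by $\gamma-K$. As $K$ and $f_i$ generate $N$, all pairs with $\xi\in\{f_i,-K-f_i\}$ lie in one equivalence class. It remains to connect the classes for $i=1$ and $i=2$.

If $d=4$, then $f_2=-K-f_1$. If $d=2$, then the pairs with $\xi=-K-f_1=(0,-1)$ are orthogonal, and transposing gives $\xi=(0,1)=-K-f_2$. If $d=1$, then by (\ref{A2}) a pair with $\xi=(-1,1)$ mutates to a mixed pair with difference $(\frac12,-\frac12)$. Its rotation has difference $(\frac12,\frac12)$, and so mutates to a pair with $\xi=(-1,-1)$.
\end{proof}

\section{The Class of Maximal Collections}

\begin{Thm}\label{main}
Let $X$ be a del Pezzo surface over a field of characteristic zero. Then any two maximal exceptional collections on $X$ are equivalent.
\end{Thm}

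\begin{proof}
If $X$ is minimal, this is Propositions \ref{rho1-small}, \ref{large} and \ref{rho2-small}. Otherwise $X$ is the blow-up of a del Pezzo surface $X'$ in a closed point. The theorem holds for $X'$ by induction on $\rho$, and hence for $X$ by Theorem \ref{contraction}.
\end{proof}

The members of a collection have linearly independent classes in $K_0(\bar X)$, so every collection extends to a maximal one. Lemma \ref{formal} and the same induction now give the following.

\begin{Cor}\label{invariants}
The residual category of a maximal collection on $X$, and the list of endomorphism algebras of its members, are independent of the collection. Let $X\to X'$ be a contraction to a minimal surface.
\begin{enumerate}
\item If $K_{X'}^2\geq5$, then every exceptional collection extends to a full one, of length $\rho+2$. The braid group acts transitively on the full collections.
\item If $K_{X'}^2\leq4$, then every maximal collection has length $\rho$. Its residual category is equivalent to $\Ob_{X'}^\perp$ if $X'$ has Picard rank one, and otherwise to $(\Ob_{X'},L_f)^\perp$, where $f$ is the fibre class of either conic bundle on $X'$.
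\end{enumerate}
\end{Cor}

There is also a version for group actions. If a finite group $\Gamma$ acts on a complex del Pezzo surface $Y$, then by a block we mean a $\Gamma$-orbit of pairwise orthogonal exceptional sheaves.

\begin{Cor}
Any two maximal semiorthogonal sequences of blocks on $Y$ are related by mutations and rotations of blocks.
\end{Cor}

\begin{proof}
Choose a Galois extension $k'/k$ with group $\Gamma$ and with $k\supset\mathbb C$, and put $X:=(Y\times k')/\Gamma$. By Theorem \ref{KO}(5), every exceptional sheaf on $\bar X=Y\times\bar k$ comes from $Y$, and $G$ acts on these sheaves through $\Gamma$. Now apply Lemma \ref{constituents} and Theorem \ref{main}.
\end{proof}

\section{Rationality}\label{sec-rational}

Now let $k$ be any perfect field, and let $X$ be any geometrically rational smooth projective surface. We use the following results of Manin and Iskovskikh \cite{Iskovskikh1,Iskovskikh2,Manin}. The surface $X$ is obtained from a minimal surface $X'$ by successively blowing up closed points. Either $X'$ is a del Pezzo surface of Picard rank one, or it is a conic bundle of Picard rank two over a conic, with $K_{X'}^2=8$ or $K_{X'}^2\leq4$. Moreover, $X$ is rational if and only if $K_{X'}^2\geq5$ and $X'(k)\neq\emptyset$.

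Let $R(X)$ be the orthogonal complement of $\Pic(\bar X)^G$ in $\Pic(\bar X)$, equipped with the negative of the intersection form. The group $G$ acts through a finite quotient, and $R(X)$ is the kernel of averaging over this quotient. As usual, $A_{p-1}$ is the lattice of vectors in $\ZZ^p$ with coordinate sum zero.

\begin{Prop}\label{type-A}
Let $(E_1,\ldots,E_m)$ be a full exceptional collection on $X$, where $E_i$ has $p_i$ constituents. Then $R(X)$ is isometric to the orthogonal sum of the lattices $A_{p_i-1}$.
\end{Prop}

\begin{proof}
The map $(\rk,c_1,\chi)$ is a $G$-equivariant isomorphism
\[ K_0(\bar X)\to\ZZ\oplus\Pic(\bar X)\oplus\ZZ. \]
It identifies the kernel $R$ of averaging on $K_0(\bar X)$ with $R(X)$. For classes of rank zero we have $\chi(y,z)=-c_1(y)\cdot c_1(z)$. So the Euler form is symmetric on $R$, and is the form of $R(X)$.

On the other hand, the constituents $P_{ij}$ of the $E_i$ form a full collection on $\bar X$, and hence a basis of $K_0(\bar X)$ whose $G$-orbits are indexed by $i$. Thus $R=\bigoplus R_i$, where $R_i$ consists of the sums $\sum_jn_j[P_{ij}]$ with $\sum_jn_j=0$. The constituents of $E_i$ are pairwise orthogonal, so $R_i\cong A_{p_i-1}$. Finally $\chi(R_{i'},R_i)=0$ for $i<i'$, and by symmetry the sum is orthogonal.
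\end{proof}

\begin{Lem}\label{type-DE}
If $K_{X'}^2\leq4$, then $R(X)$ is not an orthogonal sum of lattices of type $A$.
\end{Lem}

\begin{proof}
Blowing up a closed point of degree $p$ adds to the geometric Picard lattice an orthogonal summand $\ZZ^p$, whose basis is permuted transitively. It therefore adds $A_{p-1}$ to $R$.

If $X'$ has Picard rank one, then $R(X')=K^\perp$ is $D_5$, $E_6$, $E_7$ or $E_8$ \cite{Manin}. Otherwise $R(X')=\{K,f\}^\perp$, where $f$ is the fibre class. There are $r=8-K_{X'}^2\geq4$ reducible geometric fibres, and we choose a component $C_i$ of each. Then $f,C_1,\ldots,C_r$ is a basis of $f^\perp$. The class $nf+\sum n_iC_i$ has square $-\sum n_i^2$, and is orthogonal to $K$ exactly when $\sum n_i=-2n$. So $R(X')\cong D_r$.

In an orthogonal sum of root lattices, each vector of norm two lies in one of the summands. Hence the root system of $R(X)$ has an irreducible component of type $D_r$ with $r\geq4$, or of type $E$.
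\end{proof}

\begin{Thm}\label{rational}
Let $X$ be a geometrically rational smooth projective surface over a perfect field, and let $X\to X'$ be a contraction to a minimal surface.
\begin{enumerate}
\item $X$ has a full exceptional collection if and only if $K_{X'}^2\geq5$.
\item $X$ is rational if and only if it has a full exceptional collection whose endomorphism algebras are fields.
\end{enumerate}
\end{Thm}

\begin{proof}
If there is a full collection, then $K_{X'}^2\geq5$ by Proposition \ref{type-A} and Lemma \ref{type-DE}.

Conversely, suppose that $K_{X'}^2\geq5$. If $X'$ has Picard rank one, then it has a full collection, whose endomorphism algebras are fields when $X'$ is rational \cite{AB1}. Otherwise $\bar X'$ is a Hirzebruch surface and $G$ acts trivially on its Picard group. A full collection of four line bundles then descends by Lemma \ref{constituents}, and it descends to line bundles when $X'(k)\neq\emptyset$. Each blow-up adds one member, whose endomorphism algebra is the residue field \cite{Orlov}. This proves (1) and the `only if' part of (2).

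Now suppose that $X$ has a full collection whose endomorphism algebras are fields. By Lemma \ref{constituents}, the classes $[\bar E_i]$ are the orbit sums in a permutation basis of $K_0(\bar X)$, so they span $K_0(\bar X)^G$. In particular, the class of a point of $\bar X$ comes from $K_0(X)$. Taking its second Chern class gives a zero-cycle of degree one on $X$, and hence on $X'$.

We know that $K_{X'}^2\geq5$, so it remains to recall why $X'$ has a rational point. In degree nine, the Brauer class of $X'$ is killed by extensions of coprime degrees, so is trivial. In degree five there is always a rational point \cite{SD}. In degree six, the complement of the six lines is a torsor under a torus \cite{Manin}. The zero-cycle can be moved into this open set, so the torsor is trivial by corestriction. In degree eight we use that a conic with a point of odd degree is split. If $X'$ has Picard rank one, then it is the Weil restriction of a conic along a quadratic extension, and this conic is split. Otherwise $X'$ is a smooth conic fibration whose base is split. Its class in $\Br(\PP^1_k)=\Br(k)$ has order at most two and is killed by an extension of odd degree, so it vanishes.
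\end{proof}

For instance, the stably rational but irrational surfaces of \cite{BCSS} have no full exceptional collection, and neither does any of their blow-ups. Since a full collection on a surface gives one over $\bar k$, we also obtain the following reduction.

\begin{Cor}
Let $k$ be a perfect field. Suppose that every smooth projective surface over $\bar k$ with a full exceptional collection is rational. Then so is every smooth projective geometrically integral surface over $k$ having a full exceptional collection whose endomorphism algebras are fields.
\end{Cor}

\end{document}
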